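\documentclass[10pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[T1]{fontenc}
\usepackage{hyperref}

\newtheorem{proposition}{Proposition}[section]
\newtheorem{lem}[proposition]{Lemma}
\newtheorem{defi}[proposition]{Definition}
\newtheorem{theo}[proposition]{Theorem}

\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\V}{\mathcal V}
\newcommand{\Err}{\mathcal E}
\newcommand{\eps}{\varepsilon}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\begin{document}

\title[The three-dimensional Manhattan lattice]{The invariance principle on the three-dimensional Manhattan lattice by a leading log expansion}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Orient each axis-parallel line of $\Z^3$ by a fair coin, and let a particle follow each of the three lines through its position at rate one. Dimension three is critical for this walk. The perturbation series for its diffusivity is a series in a large logarithm, and its mean square displacement was conjectured to grow like $t\sqrt{\log t}$.

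We prove that the mean square displacement is asymptotic to $3\sqrt{2/\pi}\;t\sqrt{\log t}$, on average and for almost every orientation. We also prove that, for almost every orientation, the rescaled walk converges to Brownian motion. The proof resembles the way Courtiel and Yeats organize log expansions of Dyson--Schwinger equations: the simplest insertions are summed exactly, and only finitely many other types of term need to be kept.
\end{abstract}

\maketitle

\section{Introduction}

A divergence-free random drift speeds up a random walk. When the correlations of the drift decay at a critical rate, every length scale adds to the diffusivity, which then grows like a power of $\log t$. The simplest lattice model with this behaviour is the three-dimensional version of the randomly oriented Manhattan lattice of Redner \cite{Red} and Bouchaud et al.\ \cite{BGKPR}.

\begin{defi}[Manhattan walk]
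Under $\mathbb P$, give each line $\xi=x+\Z e_i$ of $\Z^3$ an independent uniform sign $\omega(\xi)\in\{-1,1\}$. Under $P^\omega$, the walk $(X_t)_{t\ge0}$ starts at $0$ and, for each $i\in\{1,2,3\}$, jumps from $x$ to $x+\omega(x+\Z e_i)e_i$ at rate $1$. The annealed expectation is $\mathbf E=\E E^\omega$.
\end{defi}

Our result gives the exact growth and the scaling limit of this walk.

\begin{theo}\label{main}
Let $\sigma_t^2=\sqrt{2/\pi}\;t\sqrt{\log t}$.
\begin{enumerate}
\item As $t\to\infty$,
\[
\mathbf E|X_t|^2=3\sigma_t^2\bigl(1+O((\log t)^{-1/5})\bigr).
\]
For $\mathbb P$-almost every $\omega$, the same estimate holds for $E^\omega|X_t|^2$.
\item For $\mathbb P$-almost every $\omega$, the process $(X_{tT}/\sigma_T)_{t\ge0}$ converges in law under $P^\omega$, as $T\to\infty$, to standard Brownian motion in $\mathbb R^3$. The convergence is in the Skorokhod topology.
\end{enumerate}
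\end{theo}

Ledger, T\'oth and Valk\'o \cite{LTV} bounded $\mathbf E|X_t|^2$ between $t\log\log t$ and $t\log t$, in the sense of Laplace transforms, and conjectured the order $t\sqrt{\log t}$. The closest recent work is Nguyen's preprint \cite{Ng} on the superdiffusivity of this walk. We know that preprint only in part and use nothing from it. To our knowledge, neither the constant nor a limit theorem, annealed or quenched, has been obtained before. In dimensions four and higher the walk is diffusive and satisfies a central limit theorem \cite{KT,Tot}.

The continuum counterpart of the model is diffusion in the curl of the planar Gaussian free field. After \cite{TV}, its order of growth was found in \cite{CHT,CMOW}. Armstrong, Bou-Rabee and Kuusi \cite{ABK} then found the constant and proved a quenched invariance principle. Their hypotheses fail for the Manhattan lattice. Section~\ref{compare} compares the two arguments.

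Our argument has a parallel in the work of Courtiel and Yeats \cite{CY}, who compute the next-to${}^k$ leading logs of a Dyson--Schwinger equation from chord diagrams. In their setting, the sum over all ways to put a root chord on a diagram depends on the diagram only through one number. Repeated insertions are therefore summed by a first-order differential equation, which in the Yukawa case gives $\sqrt{1+2a_{1,0}z}$. All other features of a diagram are recorded in its type, and only finitely many types matter at a given order.

Their theorems concern formal power series. Here the counterpart of the sum over insertions is an actual function of the environment, a corrector, which is built in Section~\ref{sec:corr}. Section~\ref{sec:comp} shows that this function acts on larger scales through one number, expands what is left by type, and solves the resulting equation. Section~\ref{sec:walk} returns to the walk.

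\section{Background}

\subsection{The environment seen from the walker}

We work in $L^2(\mathbb P)$, with inner product $\ip\cdot\cdot$ and norm $\|\cdot\|$, and we write $f^\circ=f-\E f$. Let $(\tau_x\omega)(\xi)=\omega(\xi+x)$, $U_xf=f\circ\tau_x$, $U_i=U_{e_i}$ and $\omega_i=\omega(\Z e_i)$. Set
\[
\nabla_i=U_i-1,\qquad \partial_i=\tfrac12(U_i-U_i^{-1}),\qquad S_i=\tfrac12\nabla_i^*\nabla_i,\qquad \delta_i=\omega_i\partial_i-S_i .
\]
Then $\delta_if(\omega)=f(\tau_{\omega_ie_i}\omega)-f(\omega)$. Since $U_i\omega_i=\omega_i$, the map $\omega\mapsto\tau_{\omega_ie_i}\omega$ preserves both $\mathbb P$ and $\omega_i$. Hence $\eta_t=\tau_{X_t}\omega$ is a stationary Markov process under the annealed law. Its generator is $\sum_i\delta_i=-H$, where
\[
H=S-A,\qquad S=\sum_iS_i,\qquad Af=\sum_i\omega_i\partial_if=\sum_i\partial_i(\omega_if).
\]
Here $0\le S\le6$ and $A^*=-A$. We use the dual pair of norms
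\[
\|f\|_{\pm,R}^2=\ip f{(S+R^{-2})^{\pm1}f},
\]
and omit $R$ when it is infinite. In particular $\ip f{Hf}=\|f\|_+^2$. Applying $j$ of the operators $\nabla_i,\nabla_i^*,\partial_i$ to $f$ gives a function of norm at most $2^{j/2}\|S^{j/2}f\|$. Finally, let $\Pi_\eps$ be the spectral projection on $\{S\le\eps^2\}$, and put
\[
[F]=\sup_{\eps>0}\eps^{-1}\|\Pi_\eps F\| .
\]

\subsection{Degree, radius and scale}

\begin{defi}[Degree and radius]
A function has \emph{degree} at most $n$ if its Fourier--Walsh expansion contains only products of at most $n$ signs. It has \emph{radius} at most $R$ if it depends only on the lines that meet $[-R,R]^3$. The centred functions with both properties form the finite-dimensional space $\V(n,R)$.
\end{defi}

Functions of the shifts $U_x$ preserve the degree. Bonami's inequality \cite{Bon} states that
\begin{equation}\label{hyp}
\|f\|_{L^p}\le(p-1)^{n/2}\|f\|\qquad(p\ge2,\ \deg f\le n).
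\end{equation}
H\"older's inequality with exponents $2+2/n$ and $2n+2$ then gives
\begin{equation}\label{prod}
\|fg\|\le e\,(2n+1)^{k/2}\|f\|\|g\|\qquad(\deg f\le n,\ \deg g\le k).
\end{equation}
We use \eqref{prod}, often without comment, whenever one factor has bounded degree.

To separate scales, let $b\ge0$ and $K=\lceil e^b\rceil$. Define the Fej\'er polynomial $\varphi$, of degree $K-1$, by $\varphi(6\sin^2\theta)=(\sin K\theta/(K\sin\theta))^2$. On $[0,6]$ it satisfies
\begin{equation}\label{fejer}
\max(0,1-K^2x/3)\le\varphi(x)\le\min\bigl(1,6/(K^2x)\bigr).
\end{equation}
Put $\Phi_b=\varphi(S)$ and $G_b=(1-\varphi(S))/S$. Both are polynomials in $S$, and they increase the radius by at most $e^b$.

\begin{lem}\label{tools}
Let $R\ge2$.
\begin{enumerate}
\item[(a)] We have $[F]\le\|F\|_-$, $\ \|F\|_{-,R}\le C\sqrt{\log R}\,[F]$ and $\|\Phi_bF\|\le Ce^{-b}[F]$.
\item[(b)] If $F$ is centred and has radius at most $R$, then $\|F\|\le CR\|F\|_+$ and $[F]\le C\|F\|_{-,R}\le CR\|F\|$.
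\item[(c)] If $F$ is centred and $v$ has radius at most $R$, then $|\ip Fv|\le C\sqrt{\log R}\,[F]\,\|v\|_+$.
\item[(d)] If $\deg F\le n$ and $\deg g\le k$, where $n\ge1$, then
\[
\|Fg\|_{-,R}\le C_kn^{k/2}\sqrt{\log R}\,[F]\,(\|g\|+R\|g\|_+).
\]
\end{enumerate}
\end{lem}

\begin{proof}
(a) The first bound is immediate. For the others, split the spectrum of $\sqrt S$ dyadically above $1/R$, respectively above $1/K$, and use \eqref{fejer}.

(b) The variables $F$ and $U_xF$ are independent unless two coordinates of $x$ lie in $[-2R,2R]$. With $x=(N,N,N)$ and $N=\lceil3R\rceil$ we get $\sqrt2\|F\|=\|U_xF-F\|\le CR\|F\|_+$.

Next we show that
\begin{equation}\label{weak}
\|\Pi_\eps F\|\le C\eps R\|F\| .
\end{equation}
We may assume $\eps<1/(10R)$. Let $N=\lfloor1/(10\eps)\rfloor$, and let $\bar F$ be the average of $U_xF$ over $x\in[0,N)^3$. For these $x$, the operator $U_x-1$ has norm at most $1/2$ on the range of $\Pi_\eps$. So $\|\Pi_\eps F\|\le2\|\bar F\|$, while independence gives $\|\bar F\|^2\le CR^2N^{-2}\|F\|^2$. This proves \eqref{weak}.

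It remains to show $\|\Pi_\eps F\|\le C\eps\|F\|_{-,R}$. This is immediate for $\eps\ge1/(2R)$. For smaller $\eps$, take $b=\log R$ and apply \eqref{weak} to $\Phi_bF$. By \eqref{fejer},
\[
\|\Pi_\eps F\|\le\tfrac32\|\Pi_\eps\Phi_bF\|\le C\eps R\|\Phi_bF\|\le C\eps\|F\|_{-,R}.
\]

(c) Apply (a) and (b) to $|\ip Fv|\le\|F\|_{-,R}\|v^\circ\|_{+,R}$.

(d) It suffices to test $Fg$ against $v$ of degree at most $n+k$. We have $|\ip F{gv}|\le\|F\|_{-,R}\|gv\|_{+,R}$ and $\nabla_i(gv)=(U_ig)\nabla_iv+(\nabla_ig)v$. Now use \eqref{prod}, the bound $\|v\|\le R\|v\|_{+,R}$, and (a).
\end{proof}

\begin{defi}[Soft and hard drift]
The \emph{soft} and \emph{hard} parts of the drift at scale $b$ are $s_i^b=\Phi_b\omega_i$ and $h_i^b=\omega_i-s_i^b=SG_b\omega_i$.
\end{defi}

These functions are linear in the signs and invariant under $U_i$. The spectral measure of $\omega_i$ for $S$ is the law of $2-\cos q_1-\cos q_2$, with $q$ uniform on $[-\pi,\pi]^2$. It gives mass $x/(2\pi)+O(x^2)$ to $[0,x]$. Integrating \eqref{fejer} against it gives, for $b,c\ge1$,
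\begin{gather}
\ip{\omega_i}{G_b\omega_i}=\frac b\pi+O(1),\qquad\|h_i^b\|_-\le C\sqrt b,\qquad\|h_i^b-h_i^c\|_-\le C\sqrt{1+|b-c|},\label{hard}\\
\|s_i^b\|\le Ce^{-b},\qquad\|s_i^b\|_+\le C\sqrt b\,e^{-2b}.\label{soft}
\end{gather}

\subsection{The picture in terms of chord diagrams}

This subsection is motivation only, and no proof depends on it. Formally, half the variance per unit time of one coordinate is
\[
D=\tfrac12+\ip{\omega_1}{H^{-1}\omega_1}=\tfrac12+\sum_{n\ge0}\ip{\omega_1}{S^{-1}(AS^{-1})^n\omega_1}.
\]
A product of signs has mean zero unless every line occurs an even number of times. Pairing the occurrences of each line draws a rooted chord diagram, and each chord carries a length scale.

By \eqref{hard}, a bare root chord of scale $e^\ell$ contributes $d\ell/\pi$. Summing over everything inserted under it at smaller scales should replace $S$ by $2D(\ell)S$. Hence
\begin{equation}\label{ode}
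D'(\ell)=\frac1{2\pi D(\ell)},\qquad\text{so that}\qquad 2D(\ell)=\sqrt{1+4\ell/\pi}.
\end{equation}
This is the Yukawa leading log of \cite[Section 4.1]{CY} with $a_{1,0}=2/\pi$. Taking $\ell=\frac12\log t$ predicts Theorem~\ref{main}. The series diverges and the model has no small coupling constant, so \eqref{ode} needs a proof of another kind.

\section{Summing the insertions}\label{sec:corr}

\subsection{The cost of one line}

The next lemma rests on the split into diagonal and off-diagonal terms that is standard in the resolvent method \cite{LQSY,Yau,CHT}. It is essential that $n$ and $\log R$ are added in \eqref{sector}, and not multiplied.

\begin{lem}\label{line}
For $n\ge1$, $R\ge2$ and $f\in\V(n,R)$,
\begin{align}
\|Af\|_-&\le C\sqrt{n+\log R}\;\|f\|_+,\label{sector}\\
[(\omega_if)^\circ]&\le CR\sqrt{n\log R}\;\|f\|_+ .\label{flux}
\end{align}
\end{lem}

\begin{proof}
Multiplication by $\omega_i$ is $\alpha_i^*+\alpha_i$. Here $\alpha_i^*$ adds the line $\Z e_i$ to a monomial that does not contain it, and kills the other monomials. Both $\alpha_i^*$ and its adjoint $\alpha_i$ commute with $\partial_i$. Different degrees are orthogonal for all our Hilbert norms, so we first consider $g$ homogeneous of degree $k\le n$.

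View the coefficients of $g$ as a symmetric function of $k$ lines that vanishes when two lines coincide. The lines form three copies of $\Z^2$. Their Fourier dual is the disjoint union of the tori $\Xi_i=\{q\in[-\pi,\pi]^3:q_i=0\}$, each with its uniform probability measure. In these variables $\|g\|^2=\frac1{k!}\int|\hat g|^2$. The operator $S$ is multiplication by $S(P)=\sum_j(1-\cos P_j)\asymp|P|^2$, where $P\in[-\pi,\pi]^3$ is the sum of the arguments modulo $2\pi$.

The function $\alpha_i^*g$ is obtained by inserting $\Z e_i$ in each of $k+1$ positions, summing, and erasing the values at coinciding lines. The erasure is an orthogonal projection that commutes with shifts. So for any function $\theta\ge0$ of $S$, expanding the square gives $\ip{\alpha_i^*g}{\theta\alpha_i^*g}\le I+kJ$, where
\begin{align*}
I&=\frac1{k!}\int|\hat g(\mathbf q)|^2\int_{\Xi_i}\theta(P+q)\,dq\,d\mathbf q,\\
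J&=\frac1{k!}\int\!\!\int_{\Xi_i^2}\theta(P'+q+q')\,|\hat g(\mathbf q',q)|\,|\hat g(\mathbf q',q')|\,dq\,dq'\,d\mathbf q'.
\end{align*}
Here $\mathbf q'$ has $k-1$ entries, with sum $P'$. By Cauchy--Schwarz, $J\le I$. Taking $\theta=\Pi_\eps$ and $\theta=(S+R^{-2})^{-1}$, we find for all $g$ of degree at most $n$
\begin{equation}\label{crude}
[\alpha_i^*g]\le C\sqrt n\,\|g\|,\qquad\|\alpha_i^*g\|_{-,R}\le C\sqrt{n\log R}\,\|g\| .
\end{equation}
By duality, $\|\alpha_if\|\le C\sqrt{n\log R}\,\|f\|_{+,R}$. Now $(\omega_if)^\circ=\alpha_i^*f+(\alpha_if)^\circ$, and $\alpha_if$ has radius at most $R$. So \eqref{flux} follows from \eqref{crude} and Lemma~\ref{tools}(b).

For \eqref{sector}, take $g=\partial_iv$, so that $|\hat g|\le|P_i||\hat v|$, and take $\theta\le S^{-1}$. In $J$, both $q$ and $q'$ have $i$th coordinate zero. Thus $J/\|v\|_+^2$ is at most the supremum over $P'$ of the Hilbert--Schmidt norm on $L^2(\Xi_i)$ of the kernel
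\[
\frac{(P'_i)^2}{\sqrt{S(P'+q)S(P'+q')}\;S(P'+q+q')}.
\]
Square the kernel and use $2/(xy)\le x^{-2}+y^{-2}$. This bounds its norm by $(P'_i)^2\int_{\Xi_i}S(P'+q)^{-2}dq\le C$. Hence $J\le C\|v\|_+^2$.

If $\theta=(S+R^{-2})^{-1}$, then $I\le C\log R\,\|v\|_+^2$. If $\theta=S^{-1}$, then $I\le C\log R\,\|v\|_{+,R}^2$, because $P_i^2\log(C/P_i^2)\le C(P_i^2\log R+R^{-2})$. Therefore, for $v$ of degree at most $n$,
\[
\|\alpha_i^*\partial_iv\|_{-,R}\le C\sqrt{n+\log R}\,\|v\|_+,\qquad\|\alpha_i^*\partial_iv\|_-\le C\sqrt{n+\log R}\,\|v\|_{+,R}.
\]
The second bound controls $\|\alpha_i^*\partial_if\|_-$, and the dual of the first controls $\|\alpha_i\partial_if\|_-$. Since $\|f\|_{+,R}\le C\|f\|_+$, this proves \eqref{sector}.
\end{proof}

\subsection{Correctors for the hard drift}

From now on $\ell$ is a large real number and
\[
\Delta=\Delta(\ell)=\ell^{0.54}.
\]
A quantity is \emph{negligible} if it is $O(\ell^{-p})$ for every $p$. We write $x\simeq y$ if $x-y$ is negligible, and $x\preceq y$ if $x\le\ell^Cy$. The scales that occur in any one argument are comparable, so it does not matter which of them is used in these definitions.

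\begin{proposition}\label{corr}
There are functions $\chi_i^\ell\in\V(\ell^{0.52},\exp(\ell+\ell^{0.53}))$, $i=1,2,3$, with the following properties.
\begin{enumerate}
\item The residual $r_i^\ell=H\chi_i^\ell-h_i^\ell$ has negligible norm $\|r_i^\ell\|_-$.
\item We have $\|\chi_i^\ell\|_+^2=\ip{h_i^\ell}{\chi_i^\ell}\le C\ell$.
\item The matrices $\ip{\omega_i}{\chi_j^\ell}$ and $\ip{\chi_i^\ell}{S\chi_j^\ell}$ are multiples of the identity.
\end{enumerate}
\end{proposition}

The proof follows the graded sector argument of Sethuraman, Varadhan and Yau \cite{SVY}, except that we grade by the degree and the logarithm of the radius together.

\begin{proof}
Let $m=\lfloor\ell^{0.52}\rfloor$. For $1\le n\le m$, let $R_n=\exp(\ell+n\ell^{0.01})$ and $\V_n=\V(n,R_n)$. In this proof, orthogonality refers to $\ip\cdot{S\,\cdot}$, and $Q_n$ is the orthogonal projection on $\V_n$.

By \eqref{sector}, $\|Af\|_-\le\kappa\|f\|_+$ on $\V_m$, with $\kappa=C\sqrt\ell$. Moreover $A$ almost respects the grading. Indeed, let $f\in\V_n$ with $n<m$, and let $e^b=R_{n+1}/2$. Then $Af=SG_bAf+\Phi_bAf$ and $G_bAf\in\V_{n+1}$. By Lemma~\ref{tools}(a) and \eqref{flux},
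\[
\|\Phi_bAf\|_-\le C\sum_j\|\Phi_b(\omega_jf)^\circ\|\le\beta\|f\|_+,\qquad\beta=C\ell\exp(-\ell^{0.01}).
\]
Consequently
\begin{equation}\label{band}
|\ip{Af}v|\le\beta\|f\|_+\|v\|_+\qquad(f\in\V_n,\ v\perp\V_{n+1}).
\end{equation}

Write $h=h_i^\ell$. Let $\chi\in\V_m$ solve $\ip{H\chi}v=\ip hv$ for all $v\in\V_m$. The solution exists and is unique, because $\ip{Hv}v=\|v\|_+^2>0$ for nonzero $v\in\V_m$. Taking $v=\chi$ and using \eqref{hard} proves (2). The signed permutations of the axes preserve $H$ and $\V_m$, and they act on $(\omega_i)$ and $(h_i^\ell)$ as on vectors. By uniqueness they act in the same way on $(\chi_i^\ell)$, which proves (3).

Put $t_n=\chi-Q_n\chi$ and $u_n=t_{n-1}-t_n\in\V_n$. Since $h\in S\V_1$, we have $\ip h{t_n}=0$. For $2\le n<m$, test the equation against $t_n$ and use $A^*=-A$:
\[
\|t_n\|_+^2=\ip{AQ_n\chi}{t_n}=\ip{Au_n}{u_{n+1}}+\ip{Au_n}{t_{n+1}}+\ip{AQ_{n-1}\chi}{t_n}.
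\]
The first term on the right is at most
\[
\tfrac\kappa2(\|u_n\|_+^2+\|u_{n+1}\|_+^2)=\tfrac\kappa2(\|t_{n-1}\|_+^2-\|t_{n+1}\|_+^2).
\]
The other two are bounded by \eqref{band}. As $\|t_{n+1}\|_+\le\|t_n\|_+$, we obtain
\[
\|t_{n+1}\|_+^2\le\frac\kappa{\kappa+2}\|t_{n-1}\|_+^2+2\beta\|\chi\|_+^2 .
\]
Since $m/\kappa\asymp\ell^{0.02}$, it follows that $\|t_{m-1}\|_+$ is negligible.

Finally, take any $v\in L^2(\mathbb P)$ and put $v'=v-Q_mv$. Then
\[
|\ip{H\chi-h}v|=|\ip{A\chi}{v'}|\le|\ip{AQ_{m-1}\chi}{v'}|+|\ip{At_{m-1}}{v'}|\le(\beta\|\chi\|_++\kappa\|t_{m-1}\|_+)\|v\|_+ .
\]
This proves (1).
\end{proof}

\begin{defi}[Diffusivity and energy]
We set $D(\ell)=\frac12+\ip{\omega_1}{\chi_1^\ell}$ and $Z(\ell)=\|\chi_1^\ell\|_+^2$.
\end{defi}

By Lemma~\ref{tools}, $|D(\ell)|\le C\ell$. If $b\ge\ell+\Delta$, then $\|s_1^b\|\|\chi_1^\ell\|$ is negligible. Therefore
\begin{equation}\label{DZ}
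\ip{h_1^b}{\chi_1^\ell}\simeq D(\ell)-\tfrac12,\qquad D(\ell)-\tfrac12-Z(\ell)\simeq\ip{h_1^{\ell+\Delta}-h_1^\ell}{\chi_1^\ell}.
\end{equation}
By \eqref{hard}, the last expression is $O(\sqrt{\Delta Z(\ell)})$. Hence
\begin{equation}\label{Zbound}
Z(\ell)\le C(|D(\ell)|+\Delta).
\end{equation}

Reversing all the signs exchanges $H$ and $H^*$. So $\tilde\chi_i^\ell(\omega)=-\chi_i^\ell(-\omega)$ satisfies
\begin{equation}\label{rev}
\|H^*\tilde\chi_i^\ell-h_i^\ell\|_-\simeq0,\qquad\ip F{\tilde\chi_i^\ell}=\ip F{\chi_i^\ell}\quad\text{for every linear }F .
\end{equation}

\section{Computation of the diffusivity}\label{sec:comp}

This section proves the following rigorous form of \eqref{ode}.

\begin{theo}\label{diff}
Both $D(\ell)$ and $Z(\ell)$ are equal to $\sqrt{\ell/\pi}\,(1+O(\ell^{-0.23}))$.
\end{theo}

\subsection{Three lemmas on insertion}

Fix the constant $C_0=20\cdot9^{200}$.

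\begin{defi}[Slow function, insertion, defect]
Let $\Delta\le w\le C_0\Delta$. A function $\psi$ is \emph{$(\ell,w)$-slow} if
\[
\psi\in\V(201,e^{\ell+w}),\qquad\|\psi\|_+\le\ell,\qquad\|S^{3/2}\psi\|\le e^{-2\ell+w}.
\]
With $a=\ell-4w$, its \emph{insertion} and its \emph{defect} are
\[
W\psi=\psi+\sum_j\chi_j^a\,\partial_j\psi,\qquad B\psi=\sum_js_j^a\,\partial_j\psi=\sum_j\partial_j(s_j^a\psi).
\]
\end{defi}

In homogenization theory, $W\psi$ is known as the two-scale expansion. In the three lemmas, $\psi$ is $(\ell,w)$-slow, $\chi_j=\chi_j^a$, $r_j=r_j^a$ and $R=e^{\ell-3w}$. The radius of $\chi_j$ is at most $R$. Lemma~\ref{tools}(b), Cauchy--Schwarz and \eqref{flux} give
\begin{equation}\label{sizes}
\|\psi\|\preceq e^{\ell+w},\qquad\|S\psi\|\preceq e^{-\ell+w/2},\qquad\|\chi_j\|+\|G_a\omega_j\|+[(\omega_i\chi_j)^\circ]\preceq R .
\end{equation}

The first lemma plays the role of the root insertion count of \cite[Section 3]{CY}. Whatever the corrector looks like, it acts on $\psi$ only through the number $D(a)$.

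\begin{lem}\label{insert}
We have $HW\psi=2D(a)S\psi-B\psi+\Err$, where $[\Err]$ is negligible.
\end{lem}

\begin{proof}
Put $\chi_{ij}=\chi_j+\delta_i\chi_j$. Then $\omega_i\chi_{ij}=(1-S_i)(\omega_i\chi_j)+\partial_i\chi_j$. Its mean is $(D(a)-\frac12)\mathbf 1_{i=j}$, and $F_{ij}=(\omega_i\chi_{ij})^\circ$ satisfies $[F_{ij}]\preceq R$ by \eqref{sizes}. The identities
\[
\delta_i(\chi_jg)=(\delta_i\chi_j)g+\chi_{ij}(\omega_i\partial_ig-S_ig),\qquad-\partial_i^2=2S_i-S_i^2
\]
give the stated formula with
\[
\Err=\sum_jr_j\,\partial_j\psi-\sum_{i,j}F_{ij}\,\partial_i\partial_j\psi+\sum_{i,j}\chi_{ij}\,S_i\partial_j\psi-\bigl(D(a)-\tfrac12\bigr)\sum_iS_i^2\psi .
\]
The function $\Err$ is centred, since $HW\psi$, $S\psi$ and $B\psi$ are. Its radius is at most $\rho=2e^{\ell+w}$. By Lemma~\ref{tools}(b), it suffices to bound the four sums in $\|\cdot\|_{-,\rho}$.

We have $\|\cdot\|_{-,\rho}\le\rho\|\cdot\|$. So the last two sums are $\preceq\rho R\|S^{3/2}\psi\|\le2e^{-w}$.

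Next, let $F$ have degree at most $\ell$ and satisfy $[F]\preceq R$. Let $g$ be a second difference of $\psi$. By Lemma~\ref{tools}(d),
\begin{equation}\label{fastslow}
\|Fg\|_{-,\rho}\preceq R\bigl(\|S\psi\|+\rho\|S^{3/2}\psi\|\bigr)\preceq e^{-w}.
\end{equation}
This takes care of the second sum.

For the first sum, fix $j$ and write $r_j=\sum_i\nabla_i^*y_i$ with $y_i=\frac12\nabla_iS^{-1}r_j$. Then $\|y_i\|\le\|r_j\|_-$ is negligible. From
\[
r_j=S\chi_j-\sum_i\partial_i(\omega_i\chi_j)^\circ-SG_a\omega_j
\]
and \eqref{sizes} we get $\|\Pi_\eps y_i\|\le\|\Pi_\eps r_j\|_-\preceq\eps R$. That is, $[y_i]\preceq R$. For any $v$,
\[
\ip{r_j\partial_j\psi}v=\sum_i\ip{y_i\,U_i\partial_j\psi}{\nabla_iv}+\sum_i\ip{y_i\,\nabla_i\partial_j\psi}v .
\]
Both sums are negligible multiples of $\|v\|_{+,\rho}$, the first by \eqref{prod} and the second by \eqref{fastslow}.
\end{proof}

The second lemma shows that a defect costs only a factor $\sqrt\Delta$.

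\begin{lem}\label{defect}
We have
\[
\|B\psi\|_-\le C\sqrt\Delta\,\|\psi\|_+,\qquad\|B\psi\|\preceq e^{-\ell+4w},\qquad\|B\psi\|_+\preceq e^{-2\ell+8w},
\]
and $\|\Phi_{\ell+7w}B\psi\|_-$ is negligible.
\end{lem}

\begin{proof}
All the functions multiplied here have bounded degree, so \eqref{prod} loses only a constant. Write $s_j^a=s_j^{\ell+w}+Sy$, with $y=(G_{\ell+w}-G_a)\omega_j$. By \eqref{soft} and Lemma~\ref{tools}(b),
\[
\|\partial_j(s_j^{\ell+w}\psi)\|_-\le Ce^{-\ell-w}\|\psi\|\le C\|\psi\|_+ .
\]
By \eqref{hard}, $\|y\|_+\le C\sqrt\Delta$. Since $U_jy=y$, two summations by parts give
\[
2\ip{(Sy)\,\partial_j\psi}v=\sum_i\ip{\nabla_iy\;U_i\partial_j\psi}{\nabla_iv}-\sum_i\ip{\nabla_iy\;\nabla_i\psi}{\partial_jv}.
\]
This is at most $C\sqrt\Delta\|\psi\|_+\|v\|_+$, which proves the first bound. The next two follow from the product rule, \eqref{soft} and \eqref{sizes}. Finally, by Lemma~\ref{tools}(a) and (b),
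\[
\|\Phi_{\ell+7w}B\psi\|_-\le C\sum_j\|\Phi_{\ell+7w}(s_j^a\psi)^\circ\|\le Ce^{-\ell-7w}\,e^{\ell+w}\,e^{-a}\|\psi\|\preceq e^{-w}.\qedhere
\]
\end{proof}

The third lemma closes the root chord, by pairing with the drift.

\begin{lem}\label{close}
We have $\|W\psi-\psi\|\preceq R$, $\ \|W\psi\|_+\preceq1$ and $\ip{\omega_i}{W\psi}\simeq\ip{\omega_i}\psi$. Up to a negligible term, both $|\ip{\omega_i}{W\psi}|$ and $|\ip{h_i^\ell}{W\psi}|$ are at most $C\sqrt\Delta\,\|\psi\|_+$.
\end{lem}

\begin{proof}
The first two bounds follow from \eqref{prod} and \eqref{sizes}. By Lemma~\ref{tools}(c),
\[
|\ip{\omega_i}{W\psi-\psi}|\le\sum_j|\ip{(\omega_i\chi_j)^\circ}{\partial_j\psi}|\preceq R\|S\psi\|\simeq0 .
\]
Also $|\ip{s_i^\ell}{W\psi-\psi}|\preceq e^{-\ell}R\simeq0$. So we may replace $W\psi$ by $\psi$ in the last claim. Write
\[
\omega_i=h_i^a+(h_i^{\ell+w}-h_i^a)+s_i^{\ell+w},\qquad h_i^\ell=h_i^a+(h_i^\ell-h_i^a).
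\]
Here $\ip{h_i^a}\psi=\ip{G_a\omega_i}{S\psi}\simeq0$ and $|\ip{s_i^{\ell+w}}\psi|\le C\|\psi\|_+$. The two differences are bounded by \eqref{hard}.
\end{proof}

\subsection{Expansion by the number of defects}

We now invert $H$ on a band of scales of the drift. The type of a term is its number of defects. Each defect gains a power of $\ell$, so finitely many types suffice, as in \cite[Section 2.3]{CY}.

\begin{defi}[Good scale]
Let $d=d(\ell)=\inf\{|D(a)|:\ell-C_0\Delta\le a\le\ell\}$. The scale $\ell$ is \emph{good} if $d\ge\frac12\ell^{0.3}$.
\end{defi}

\begin{proposition}\label{expand}
Let $\ell$ be large and good, let $b,c\in[\ell-2\Delta,\ell+2\Delta]$, and fix $i$. For $0\le k\le200$, put $w_k=5\cdot9^k\Delta$ and $a_k=\ell-4w_k$. There are $(\ell,w_k)$-slow functions $\psi_k$ with
\[
\psi_0=\frac{(G_b-G_c)\omega_i}{2D(a_0)},\qquad\|\psi_k\|_+\le C\Bigl(\frac{\sqrt\Delta}d\Bigr)^{k+1},
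\]
such that $u=\sum_{k=0}^{200}W\psi_k$ satisfies $\bigl[Hu-(h_i^b-h_i^c)\bigr]\le\ell^{-5}$.
\end{proposition}

\begin{proof}
By \eqref{hard}, $\|\psi_0\|_+\le C\sqrt\Delta/d$. By \eqref{soft}, $\|S^{3/2}\psi_0\|\le\|s_i^c-s_i^b\|_+\preceq e^{-2\ell+4\Delta}$. So $\psi_0$ is $(\ell,w_0)$-slow. Given $\psi_k$, define
\[
\psi_{k+1}=\frac{G_{\ell+7w_k}B\psi_k}{2D(a_{k+1})}.
\]
This function is centred, of degree at most $k+2$ and of radius at most $e^{\ell+9w_k}$. Since $0\le SG_{\ell+7w_k}\le1$, Lemma~\ref{defect} gives
\[
\|\psi_{k+1}\|_+\le C\frac{\sqrt\Delta}d\|\psi_k\|_+,\qquad\|S^{3/2}\psi_{k+1}\|\le\|B\psi_k\|_+\le e^{-2\ell+9w_k}.
\]
So $\psi_{k+1}$ is $(\ell,w_{k+1})$-slow. By the same lemma, $2D(a_{k+1})S\psi_{k+1}-B\psi_k$ is negligible in $\|\cdot\|_-$.

Now apply Lemma~\ref{insert} to each $\psi_k$. The sum telescopes to $Hu=h_i^b-h_i^c-B\psi_{200}$, up to an error that is negligible in $[\cdot]$. Finally,
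\[
\|B\psi_{200}\|_-\le C\sqrt\Delta\,(\sqrt\Delta/d)^{201}\le C\ell^{0.27-6.03}.\qedhere
\]
\end{proof}

\begin{proposition}\label{step}
Under the same hypotheses,
\begin{align}
D(b)-D(c)&=\frac{b-c}{2\pi D(a_0)}+O\Bigl(\frac{\Delta^{3/2}}{d^2}+\frac1d\Bigr),\label{incr}\\
D(\ell)&=\tfrac12+Z(\ell)+O(\Delta/d).\label{DZ2}
\end{align}
In particular $D(\ell)>0$.
\end{proposition}

\begin{proof}
Take $i=1$ and $y=\chi_1^b-\chi_1^c-u$. This function has radius at most $e^{2\ell}$, and $[Hy]\le2\ell^{-5}$. Lemma~\ref{tools}(c), applied to $\|y\|_+^2=\ip{Hy}y$, gives $\|y\|_+\le\ell^{-4}$. Since $[\omega_1]\le C$, a second application gives $|\ip{\omega_1}y|\le\ell^{-3}=O(1/d)$.

So $D(b)-D(c)=\ip{\omega_1}u+O(1/d)$. By Lemma~\ref{close} and \eqref{hard}, the term $k=0$ of $u$ contributes $(b-c)/(2\pi D(a_0))+O(1/d)$. The other terms contribute $O(\Delta^{3/2}/d^2)$. This proves \eqref{incr}.

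Now take $b=\ell+\Delta$ and $c=\ell$. By \eqref{DZ}, \eqref{rev} and Lemma~\ref{tools}(c),
\[
D(\ell)-\tfrac12-Z(\ell)\simeq\ip{h_1^b-h_1^c}{\tilde\chi_1^\ell}=\ip{Hu}{\tilde\chi_1^\ell}+O(\ell^{-4})=\ip u{h_1^\ell}+O(\ell^{-4}).
\]
Lemma~\ref{close} gives \eqref{DZ2}. Positivity follows because $Z(\ell)\ge0$ and $\Delta/d=o(d)$.
\end{proof}

\subsection{Existence of good scales}

The recurrence \eqref{incr} needs a starting point. The same lemmas provide one.

\begin{proposition}\label{start}
For every large $L$ there is $\ell_0\in[L,4L]$ such that $|D(a)|\ge a^{0.3}$ for all $a\in[\ell_0-2C_0\Delta(\ell_0),\ell_0]$.
\end{proposition}

\begin{proof}
Suppose not, and let $w=\Delta(4L)$. Then every subinterval of $[L,4L]$ of length $2C_0w$ contains a point $a$ with $|D(a)|\le2L^{0.3}$. Choose such points $a_1<\dots<a_{2J}$, at least $2C_0w$ apart, with $J\asymp L/w$. Let $\bar\chi$ and $\bar h$ be the averages of $\tilde\chi_1^{a_j}$ and $h_1^{a_j}$ over $J<j\le2J$. We shall see that $\bar\chi$ has too little energy to solve $H^*\bar\chi\approx\bar h$.

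\emph{The energy of $\bar\chi$.} Abbreviate $\chi^j=\chi_1^{a_j}$ and $h^j=h_1^{a_j}$. For $i<j$, \eqref{rev} and \eqref{DZ} give
\[
\ip{h^i}{\chi^j}\simeq\ip{H^*\tilde\chi^i}{\chi^j}\simeq\ip{\tilde\chi^i}{h^j}=\ip{\chi^i}{h^j}\simeq D(a_i)-\tfrac12 .
\]
Since $2S=H+H^*$, it follows that $\ip{\chi^i}{S\chi^j}\simeq D(a_i)-\frac12=O(L^{0.3})$. The diagonal terms are $Z(a_j)=O(w)$, by \eqref{Zbound}. Reversing the signs preserves these inner products, so
\begin{equation}\label{small}
\|\bar\chi\|_+^2\le C(L^{0.3}+w/J)\le CL^{0.3}.
\end{equation}

\emph{A test function.} For $1\le j\le J$, put $\ell_j=a_j+4w$ and $\psi_j=(G_{\ell_j+w}-G_{\ell_j})\omega_1$. By \eqref{hard} and \eqref{soft}, $\psi_j$ is $(\ell_j,w)$-slow and $\|\psi_j\|_+\le C\sqrt w$. Let $v=\sum_{j\le J}W\psi_j$. We have $\|v\|\preceq e^{a_J+5w}$ and $\|\omega_1-\bar h\|\le Ce^{-a_{J+1}}$. So Lemma~\ref{close} and \eqref{hard} give
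\begin{equation}\label{big}
\ip{\bar h}v\simeq\sum_{j\le J}\ip{\omega_1}{\psi_j}=J\Bigl(\frac w\pi+O(1)\Bigr)\asymp L .
\end{equation}
On the other hand, by \eqref{rev}, Lemma~\ref{insert} and Lemma~\ref{tools}(c),
\[
\ip{\bar h}v\simeq\ip{\bar\chi}{Hv}\simeq\sum_{j\le J}\ip{\bar\chi}{g_j},\qquad g_j=2D(a_j)S\psi_j-B\psi_j .
\]
Lemma~\ref{defect} gives $\|g_j\|_-^2\le CwL^{0.6}$.

The $g_j$ are almost orthogonal. For $\eps=e^{-\ell_j+5w}$, the norm $\|(1-\Pi_\eps)g_j\|_-\le\|g_j\|/\eps$ is negligible. For $\eps=\frac12e^{-\ell_j-7w}$, so is
\[
\|\Pi_\eps g_j\|_-\le2|D(a_j)|\,\eps\|\psi_j\|+\tfrac32\|\Phi_{\ell_j+7w}B\psi_j\|_- .
\]
The spectral intervals that remain are disjoint for different $j$. Hence $\|\sum_jg_j\|_-^2\le CL^{1.6}$. With \eqref{small} we get $|\ip{\bar h}v|\le CL^{0.15+0.8}$, which contradicts \eqref{big}.
\end{proof}

\subsection{Proof of Theorem~\ref{diff}}

Take $\ell_0$ from Proposition~\ref{start}, with $L$ large, and set $\ell_{j+1}=\ell_j+\Delta(\ell_j)$. We prove by induction on $j$ that
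\[
|D(\ell_j)|\ge\ell_j^{0.3},\qquad\text{and}\qquad|D(a)|\ge\tfrac34a^{0.3}\quad\text{for }\ell_0-2C_0\Delta(\ell_0)\le a\le\ell_j .
\]
This holds for $j=0$. Assume it for $j$, and write $\ell=\ell_j$.

Every scale in $[\ell-C_0\Delta,\ell]$ is then good, and in particular $D(\ell)>0$. Applying \eqref{incr} a bounded number of times gives
\begin{equation}\label{flat}
D(a)=D(\ell)+O(\Delta/d)\qquad\text{for }\ell-C_0\Delta\le a\le\ell+\Delta .
\end{equation}
Here $d\ge c\ell^{0.3}$ stands for the infimum of $d(\cdot)$ on $[\ell-C_0\Delta,\ell]$. Next use \eqref{incr} between $\ell$ and $\ell+\Delta$, and multiply it by $D(\ell+\Delta)+D(\ell)$. By \eqref{flat} we have $d(\ell)\sim D(\ell)$, and we get
\begin{equation}\label{square}
D(\ell+\Delta)^2-D(\ell)^2=\frac\Delta\pi\Bigl(1+O\Bigl(\frac{\sqrt\Delta}d+\frac1\Delta\Bigr)\Bigr).
\end{equation}
Since $\Delta/d=O(\ell^{0.24})$ and $\sqrt\Delta/d=O(\ell^{-0.03})$, equations \eqref{flat} and \eqref{square} complete the induction.

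Summing \eqref{square}, and using \eqref{flat} between consecutive $\ell_j$, gives $D(\ell)\sim\sqrt{\ell/\pi}$. So in fact $d\asymp\sqrt\ell$, and the relative error in \eqref{square} is $O(\ell^{-0.23})$. Summing again gives $D(\ell)^2=\ell/\pi+O(\ell^{0.77})$. The estimate for $Z$ follows from \eqref{DZ2}. \qed

\section{Dominance of the leading log for the walk}\label{sec:walk}

\subsection{Martingale approximation}

For $u\in L^2(\mathbb P)$, the process
\[
M^u_t=u(\eta_t)-u(\eta_0)+\int_0^tHu(\eta_z)\,dz
\]
is a martingale. Its bracket is $\int_0^t\Gamma(u)(\eta_z)\,dz$, where $\Gamma(u)=\sum_i(\delta_iu)^2$. We use the Burkholder--Rosenthal inequality for purely discontinuous martingales \cite{Nov}: for $p\ge2$ and a stopping time $\tau$,
\begin{equation}\label{BR}
\mathbf E\sup_{t\le\tau}|N_t|^p\le C_p\Bigl(\mathbf E\langle N\rangle_\tau^{p/2}+\mathbf E\sum_{t\le\tau}|N_t-N_{t-}|^p\Bigr).
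\end{equation}

Write $I_T(F)=\sup_{t\le T}|\int_0^tF(\eta_z)\,dz|$. The time-reversed process has generator $-H^*$. So $2\int_0^tSu(\eta_z)\,dz$ is the sum of a forward and a backward martingale increment, as in \cite{LZ}. For $T\ge1$, \eqref{BR} then gives
\begin{equation}\label{max}
\|I_T(Su)\|_{L^p}\le C_p\sqrt T\sum_i\|\nabla_iu\|_{L^p},\qquad\|I_T(F)\|_{L^2}\le C\sqrt T\,\|F\|_{-,\sqrt T}.
\end{equation}
For the second bound, write $F=Su+u/T$.

From now on $T=e^{2\ell}$ and $\sigma=\sigma_T$, so that $\sigma^2=2T\sqrt{\ell/\pi}$. The drift of $X$ is $(\omega_i)$. Splitting $\omega_i=SG_\ell\omega_i+s_i^\ell$, and using \eqref{hyp}, \eqref{hard}, \eqref{soft} and \eqref{max}, we get the rough bound
\begin{equation}\label{rough}
\Bigl\|\sup_{t\le T}|X_t|\Bigr\|_{L^p}\le C_p\sqrt{T\ell}.
\end{equation}

\begin{proposition}\label{mart}
For every large $T$ there is a process $M=(M_1,M_2,M_3)$, which is a martingale started at $0$ under every $P^\omega$, and a random variable $Y\ge0$ with $\mathbf EY\le C\ell^{-3}$, such that for all $t\le T$,
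\begin{align}
|M_t-M_{t-}|^2&\le TY,\label{m1}\\
\bigl|\langle M_j,M_k\rangle_t-\mathbf 1_{j=k}\,\sigma^2t/T\bigr|&\le C\ell^{-0.23}\sigma^2+TY,\label{m2}\\
|X_t-M_t|&\le C\ell^{-0.22}(\sigma+|M_t|)+\sqrt{TY}.\label{m3}
\end{align}
\end{proposition}

\begin{proof}
It is enough to find a variable $Y$ for each of the three claims. Let $c=\ell-2\Delta$ and, in vector notation,
\[
M_t=X_t+\chi^c(\eta_t)-\chi^c(\eta_0)-\int_0^t(s^c-r^c)(\eta_z)\,dz .
\]
This is the sum of $M^{\chi^c}$ and the martingale part of $X$.

\emph{Jumps and bracket.} A step in direction $i$ changes $M_j$ by $\gamma_{ij}=\omega_i\mathbf 1_{i=j}+\delta_i\chi_j^c$. By \eqref{hyp}, $\|\gamma_{ij}\|_{L^4}\le\exp(C\ell^{0.52})$. So the fourth powers of the jumps up to time $T$ have expected sum at most $T\exp(C\ell^{0.52})$. This gives \eqref{m1}.

The bracket is the time integral of $\Gamma_{jk}=\sum_i\gamma_{ij}\gamma_{ik}$. We have $\E[\omega_i\delta_if]=0$ and $\sum_i\ip{\delta_if}{\delta_ig}=2\ip f{Sg}$. So $\E\Gamma_{jk}=(1+2Z(c))\mathbf 1_{j=k}$, which Theorem~\ref{diff} evaluates. By Lemma~\ref{tools}(b), $[\Gamma_{jk}^\circ]\le e^{\ell-\Delta}$. By \eqref{max}, $I_T(\Gamma_{jk}^\circ)/T$ is therefore negligible in $L^2$. This gives \eqref{m2}. With \eqref{BR}, it also gives $\|\sup_{t\le T}|M_t|\|_{L^4}\le C\sigma$.

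\emph{The remainder.} Fix a coordinate $i$. By Theorem~\ref{diff}, the scale $\ell$ is good and $d\asymp\sqrt\ell$. Apply Proposition~\ref{expand} with $b=\ell$. Then $\|\psi_k\|_+\le C\ell^{-0.23}$ for every $k$, and
\[
s_i^c-r_i^c=s_i^\ell+Hu+\Err,\qquad[\Err]\le2\ell^{-5}.
\]
With $\Psi=\sum_k\psi_k$ and $\zeta=\chi_i^c+u-\Psi$, the $i$th coordinate of $X_t-M_t$ is
\begin{equation}\label{five}
\int_0^ts_i^\ell(\eta_z)\,dz+\int_0^t\Err(\eta_z)\,dz-\bigl(\zeta(\eta_t)-\zeta(\eta_0)\bigr)-\bigl(\Psi(\eta_t)-\Psi(\eta_0)\bigr)+M_t^u .
\end{equation}
Call an event \emph{rare} if its annealed probability is $O(\ell^{-9})$. By \eqref{rough}, the event $\sup_{t\le T}|X_t|>T$ is rare. We bound the five terms of \eqref{five} outside rare events, uniformly in $t\le T$.

\emph{First term.} For each $p$ we have $\|I_T(s_i^\ell)\|_{L^p}\le T\|s_i^\ell\|_{L^p}\le C_p\sqrt T$. So this term is at most $\sqrt T\ell^{0.03}$.

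\emph{Second term.} By \eqref{max} and Lemma~\ref{tools}(a), $\mathbf E\,I_T(\Err)^2\le CT\ell^{-9}$. So this term is at most $\sqrt T$.

\emph{Third term.} The degree of $\zeta$ is at most $2\ell^{0.52}$. By Lemmas~\ref{tools}(b) and~\ref{close}, $\|\zeta\|\le e^{\ell-\Delta}$. Taking $p=\ell$ in \eqref{hyp} gives $\mathbb P(|\zeta|>\sqrt T)\le e^{-\ell\Delta/2}$. A union bound over $|x|\le T$ shows that this term is at most $2\sqrt T$.

\emph{Fourth term.} Since $\Psi$ has bounded degree, $\|U_x\Psi-U_y\Psi\|_{L^p}\le C_p\ell^{-0.23}|x-y|$. For $p>3$, dyadic chaining in a cube gives
\[
\Bigl\|\max_{|x|\le2^n}|U_x\Psi-\Psi|\Bigr\|_{L^p}\le C_p\ell^{-0.23}\sum_{0\le j\le n}8^{(n-j)/p}\,2^j\le C_p\ell^{-0.23}\,2^n .
\]
Take $p$ large and a union bound over $n\le C\ell$. This term is then at most $\ell^{-0.22}|X_t|$.

\emph{Fifth term.} Fix $k$, and write $\psi=\psi_k$, $w=w_k$ and $\chi_j=\chi_j^{a_k}$. With $\chi_{ij}$ as in Lemma~\ref{insert},
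\[
\delta_iW\psi=\delta_i\psi+\sum_j(\delta_i\chi_j)\,\partial_j\psi+\sum_j\chi_{ij}\,\delta_i\partial_j\psi .
\]
Hence $\Gamma(W\psi)\le C(Fg+q)$, where
\[
F=1+\sum_j\Gamma(\chi_j),\qquad g=\sum_j\bigl((\nabla_j\psi)^2+(\nabla_j^*\psi)^2\bigr),
\]
and $q\ge0$ has negligible mean by \eqref{prod} and \eqref{sizes}. We have $\E F=1+6Z(a_k)\le C\sqrt\ell$ and $\|g\|_{L^p}\le C_p\ell^{-0.46}$. By Lemma~\ref{tools}(b) and (d), \eqref{hyp} and \eqref{sizes},
\[
\|F^\circ g\|_{-,\sqrt T}\preceq e^{\ell-3w}\exp(C\ell^{0.52})\,e^{w/2}\le e^{-w}\sqrt T .
\]
So $I_T(F^\circ g)/T$ is negligible in $L^2$. Outside a rare event we therefore have $\langle M^u\rangle_T\le T\ell^{0.05}$.

Stop $M^u$ at time $T$ or when its bracket reaches this value, and apply \eqref{BR} with $p$ large. By \eqref{hyp}, the jump term is at most $T\exp(C_p\ell^{0.52})\le T^{p/2}$. So the fifth term is at most $\sqrt T\ell^{0.03}$.

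\smallskip
Now $\sqrt T\ell^{0.03}\asymp\ell^{-0.22}\sigma$. Outside a rare event $\mathcal R$ we have thus shown that $|X_t-M_t|\le C\ell^{-0.22}(\sigma+|X_t|)$, and $|X_t|$ may be replaced there by $|M_t|$. Take $Y=T^{-1}\mathbf 1_{\mathcal R}\sup_{t\le T}|X_t-M_t|^2$. By Cauchy--Schwarz and the fourth moment bounds on $X$ and $M$, we have $\mathbf EY\le C\ell\cdot\ell^{-9/2}$. This gives \eqref{m3}.
\end{proof}

\subsection{Proof of Theorem~\ref{main}}

Apply Proposition~\ref{mart} with $T=2^n$, so that $\ell\asymp n$, and call the resulting variable $Y_n$. Since $\sum_n\mathbf EY_n<\infty$, we have $E^\omega Y_n\to0$ for almost every $\omega$. Fix such an $\omega$.

For $t\in[T/2,T]$, \eqref{m2} gives $E^\omega|M_t|^2=3\sigma_t^2(1+O(\ell^{-0.23}))$. Then \eqref{m3} gives $E^\omega|X_t-M_t|^2=O(\ell^{-0.44}\sigma_t^2)$. The triangle inequality proves the quenched statement in (1). The same argument with $\mathbf E$ in place of $E^\omega$ proves the annealed one.

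For (2), consider the $P^\omega$-martingales $(M_{tT}/\sigma)_{t\le1}$. By \eqref{m1}, the expected square of their largest jump tends to $0$. Their brackets are continuous and, by \eqref{m2}, converge in probability to $t$ times the identity. Under these conditions the martingale central limit theorem \cite[Theorem 7.1.4]{EK} gives convergence to standard Brownian motion. By \eqref{m3}, the process $(X_{tT}/\sigma_T)_{t\le1}$ has the same limit along $T=2^n$.

For general $T$ and any horizon $t_0$, choose a power of two $T'\in[t_0T,2t_0T)$. Then $\sigma_{T'}^2/\sigma_T^2\sim T'/T$, and Brownian scaling gives convergence on $[0,t_0]$. \qed

\section{Discussion}

\subsection{Comparison with Armstrong, Bou-Rabee and Kuusi}\label{compare}

The idea of proving a recurrence like \eqref{incr} for a running diffusivity, one band of scales at a time, is that of \cite{CMOW,ABK}. In \cite{ABK} the stream matrix is a sum of independent fields, each with a finite range of dependence. The separation of scales then comes from quantitative homogenization at high contrast. On the Manhattan lattice the drift is constant along infinite lines, and its pieces at different scales are functions of the same signs. Neither finite range nor independence is available.

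Here the separation comes from Proposition~\ref{corr}: a drift cut off at scale $e^\ell$ has an approximate corrector of radius $\exp(\ell+\ell^{0.53})$. This gap is too wide for a single two-scale expansion to give the increment of $D$. The expansion by types makes up the difference, since each defect gains a factor $\sqrt\Delta/D$. The small degree of the corrector is what makes hypercontractivity useful, and this is the source of the quenched statements.

\subsection{Outlook}

The exponent $1/5$ in Theorem~\ref{main} has not been optimized. By analogy with the next-to leading log in \cite[Section 4.1]{CY}, one expects a relative correction of order at most $\log\log t/\log t$ to the annealed mean square displacement. We have not proved this. It would require evaluating the terms with defects in Proposition~\ref{expand}, which we only bound.

The method needs a slowly growing diffusivity. It says nothing about the planar Manhattan lattice, where the predicted growth is a power of $t$ and where Bou-Rabee and Peres \cite{BP} recently proved transience.

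\end{document}
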